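# Fixed points of Hamiltonian diffeomorphisms of Poisson manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Hamiltonian diffeomorphism of a closed Poisson manifold has a fixed point, and has infinitely many if no symplectic leaf is compact. For Poisson structures defined by aspherical symplectic Lie algebroids, we prove Arnold's cup-length and Betti-number inequalities for the critical points of the action functional. These inequalities come from Lagrangian bisections inside a cotangent groupoid and a new a priori estimate for holomorphic curves.

## 1. Introduction

Let $M$ be a closed connected Poisson manifold and $H:[0,1]\times M\to\mathbb R$ a smooth function. Write $\varphi_H^\tau$ for its flow and $\varphi=\varphi_H^1$. Arnold's problem in this setting asks whether $\varphi$ must have a fixed point, and whether the topology of $M$ forces more. The symplectic theory does not answer this, because the leaves need not be compact and their dimension can jump.

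### Previous results

For symplectic $M$, a nondegenerate $\varphi$ has at least $\dim H_*(M;\mathbb Q)$ fixed points with contractible orbits (Fukaya–Ono [FO], Liu–Tian [LT]; see [AB, BX] for other coefficients). The cup-length bound holds in the aspherical case (Floer [F], Hofer [H]). It fails in general [O], and Jiao–Yuan [JY] give examples with exactly one fixed point.

For Poisson manifolds, fixed points are immediate if there is a compact leaf, or from a generating function if $H$ is $C^2$-small. The other results I know concern special structures.

* Tchuiaga–Bikorimana [TB] treat cosymplectic manifolds.
* Pelayo–Rezakhanlou [PR] prove almost-sure results for constant Poisson structures on tori, under a twist or smallness assumption.
* Brugués–Miranda–Oms [BMO] prove Arnold inequalities on classes of $b^m$-symplectic manifolds, for "admissible" Hamiltonians with a prescribed singularity along the critical hypersurface.

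The Arnold–Givental theorem [BSWX] needs a closed ambient manifold, so it does not apply to noncompact symplectic groupoids.

### New results

**Theorem 1.** *Let $K\subset M$ be a nonempty closed union of symplectic leaves.*

*(a) $\varphi$ has a fixed point in $K$. In particular, every Hamiltonian diffeomorphism of a closed Poisson manifold has a fixed point.*

*(b) If $K$ is minimal among such sets and is not a compact leaf, then $\varphi$ has infinitely many fixed points in $K$.*

There is no hypothesis on the Poisson structure. By [JY], the number one in (a) is optimal.

**Corollary 2.** *If $d_x\varphi-\mathrm{id}$ is invertible at every fixed point $x$, then $M$ is symplectic. Hence the nondegenerate Arnold inequality $\#\mathrm{Fix}\,\varphi\ge\dim H_*(M;\mathbb Q)$ holds on every closed Poisson manifold.*

A count with content beyond the symplectic case therefore needs a finer notion of nondegeneracy. Lagrangian bisections provide one.

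A *symplectic Lie algebroid* is a Lie algebroid $A\to M$, with anchor $\rho$, together with a closed nondegenerate $\omega\in\Gamma(\Lambda^2A^*)$. It defines a Poisson structure by
$$X_H=\rho(a_H),\qquad \omega(a_H,\cdot)=d_AH.$$
All regular Poisson structures and all $b^m$-symplectic structures arise this way. If a groupoid $G$ with source $s$ and target $t$ integrates $A$, then $\ker ds\cong t^*A$. So $\omega$ gives a symplectic form $\omega^R$ on each source fibre. Call $(A,\omega)$ *aspherical* if:

* **(A1)** $A$ is integrated by a Hausdorff groupoid $G$ with connected, simply connected source fibres.
* **(A2)** $\omega^R$ integrates to zero over every 2-sphere in a source fibre.
* **(A3)** No nonzero central element $z$ of an isotropy Lie algebra satisfies $\exp z=1$.

Consider smooth paths $\gamma:[0,1]\to s^{-1}(x)$ with $\gamma(0)=\gamma(1)=1_x$, where $x\in M$ is free to vary. Their action is
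$$\mathcal A_H(\gamma)=\int_{D}\omega^R+\int_0^1H_\tau(t\gamma(\tau))\,d\tau,$$
where $D$ is a disc in $s^{-1}(x)$ bounded by $\gamma$. Proposition 6 identifies the critical points of $\mathcal A_H$ with the intersection points of two Lagrangians $L_0$ and $L_H$. Distinct critical points give distinct fixed points of $\varphi$.

Call $H$ *transversal* if $L_H\pitchfork L_0$. For $A=TM$ this is the usual nondegeneracy of contractible orbits. For $A=0$ it says that $\int H_\tau\,d\tau$ is Morse. Let $\mathrm{cl}(M)$ be the largest number of positive-degree classes in $H^*(M;\mathbb F_2)$ with nonzero product.

**Theorem 3.** *Let $(A,\omega)$ be aspherical.*

*(a) For every $H$, the functional $\mathcal A_H$ has at least $\mathrm{cl}(M)+1$ critical points.*

*(b) If $H$ is transversal, it has at least $\dim H_*(M;\mathbb F_2)$ critical points.*

*(c) Let $Z\subset M$ be closed and of measure zero. The transversal $H$ with no critical point based in $Z$ form a $C^\infty$-open dense set.*

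Theorem 3 applies to every regular Poisson structure with $\pi_1$-injective, symplectically aspherical leaves. Examples are the oriented taut foliations of closed oriented 3-manifolds other than $S^2\times S^1$, with any leafwise area form. It also produces orbits away from the critical hypersurface of a $b^m$-symplectic manifold. The paper [BMO] singles out this problem and treats it for singular Hamiltonians.

**Corollary 4.** *Let $(M,Z)$ be a closed $b^m$-symplectic manifold. Suppose that the components of $Z$ are $\pi_1$-injective, and that the components of $Z$ and of $M\setminus Z$ have $\pi_2=0$. Then an open dense set of smooth Hamiltonians have at least $\dim H_*(M;\mathbb F_2)$ contractible 1-periodic orbits in $M\setminus Z$.*

I do not prove the refined count of Theorem 3 for arbitrary Poisson structures.

### Method

The starting point is the idea of Ferraro, de León, Marrero, Martín de Diego and Vaquero [FLMMV]: encode a Poisson flow by a Lagrangian bisection of a cotangent groupoid, described by a Hamilton–Jacobi generating function. They use it near the identity to construct integrators. Section 2 uses it globally, on a constraint submanifold $\Sigma\subset T^*G$. Since $\Sigma$ is in general neither compact nor convex, the main work is to confine holomorphic curves in it (Section 3). Section 4 deduces Theorem 3 and Corollary 4.

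Section 5 is independent and proves Theorem 1 and Corollary 2. It combines Lu's Gromov–Witten invariants [Lu] with a surgery by near-identity generating functions.

Throughout, $\iota_{X_F}\Omega=dF$ on a symplectic manifold with form $\Omega$.

## 2. Lagrangian bisections

Assume (A1)–(A3). Let $n=\dim M$, and let $e:M\to G$ be the unit section. For $a\in\Gamma(A)$, let $a^R$ be the right-invariant field tangent to the source fibres, and let $a^L$ be its image under inversion. Both assignments preserve brackets, and $[a^R,b^L]=0$. Thus
$$B=t^*A\oplus s^*A,\qquad \iota(a,b)=a^R+b^L,$$
is a Lie algebroid over $G$ with anchor $\iota$. It carries the closed nondegenerate form $\varpi=t^*\omega-s^*\omega$.

Along the units, $a^R+a^L=de(\rho a)$. So $\Delta(a)=(a,a)$ is a Lie algebroid morphism $A\to B$ over $e$, and $\Delta^*\varpi=0$.

**Lemma 5.** *There is $\theta\in\Gamma(B^*)$ with $d_B\theta=-\varpi$ and $\Delta^*\theta=0$.*

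*Proof.* This is a van Est argument, as in [C]. Cover $G$ by open sets carrying smooth families of paths $\gamma_k(g)$ from $1_{s(g)}$ to $g$ inside source fibres. The homotopy formula gives fibrewise primitives $\theta_k$ of $-\omega^R$.

On overlaps, $\theta_k-\theta_l$ is the fibrewise differential of a function $h_{kl}$, the signed area of a disc between $\gamma_k(g)$ and $\gamma_l(g)$. By (A2), $h_{kl}$ is a well-defined cocycle. It is smooth because discs can be moved to nearby fibres. A partition of unity writes it as a coboundary, and we obtain a global fibrewise primitive $\theta^R$ of $-\omega^R$.

The closed form $\mu=\varpi+d_B(\theta^R,0)$ vanishes on $t^*A\times t^*A$. Closedness implies that $\mu((0,b),\cdot)$ restricts to a closed 1-form on each source fibre, for every $b\in\Gamma(A)$. Let $k(b)$ be its fibrewise primitive vanishing on the units. This defines a section $k$ of $s^*A^*$. Put $\theta'=(\theta^R,k)$.

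Then $\varpi+d_B\theta'$ vanishes whenever one argument lies in $t^*A$. By closedness, its value on $(0,b),(0,b')$ is constant on source fibres. So it equals $s^*\mu_0$ for some $\mu_0\in\Gamma(\Lambda^2A^*)$. Applying $\Delta^*$ gives $\mu_0=d_A\Delta^*\theta'$. Take $\theta=\theta'-s^*\Delta^*\theta'$. ∎

Fix $\theta$. Let $q:T^*G\to G$ be the projection, $\lambda$ the tautological form, and $\Omega=-d\lambda$. Put $\bar s=sq$ and $\bar t=tq$. For a vector field $V$ on $G$ and for $\beta\in\Gamma(B)$, set
$$P_V(\xi)=\xi(V),\qquad f_\beta=P_{\iota\beta}-\theta(\beta)\circ q.$$
Define
$$\Sigma=\{\xi\in T^*G: f_\beta(\xi)=0\text{ for all }\beta\}.$$

Let $\Xi_\beta$ be the Hamiltonian field of $f_\beta$. The identities $X_{P_V}P_W=P_{[V,W]}$ and $X_{P_V}(h\circ q)=(Vh)\circ q$ give
$$\Xi_\beta f_{\beta'}=f_{[\beta,\beta']}-d_B\theta(\beta,\beta')=f_{[\beta,\beta']}+\varpi(\beta,\beta').\tag{1}$$
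For a local frame of $B$, this matrix is invertible along $\Sigma$. Hence $\Sigma$ is a properly embedded symplectic submanifold, of dimension $2\dim G-\operatorname{rank}B=2n$. Its symplectic normal bundle is spanned by the $\Xi_\beta$.

Define $\xi_x\in T^*_{1_x}G$ to be $0$ on $de(T_xM)$ and $\theta^R$ on $\ker ds$. Since $\Delta^*\theta=0$, we have $\xi_x\in\Sigma$. The form $\lambda$ vanishes on
$$L_0=\{\xi_x:x\in M\}\cong M,$$
so $L_0$ is an exact Lagrangian in $\Sigma$.

Put $\widetilde H=H\circ\bar t+f_{(a_H,0)}$. This function is affine on cotangent fibres, and its Hamiltonian field projects to the complete field $a_H^R$. So its flow $\Psi_H^\tau$ is complete. By (1), along $\Sigma$,
$$X_{\widetilde H}f_{(a,b)}=-d_AH(a)+\omega(a_H,a)=0.$$
Thus $\Psi^\tau_H$ preserves $\Sigma$ and restricts to the Hamiltonian flow of $H\circ\bar t$. Moreover,
$$\bar s\,\Psi_H^\tau=\bar s,\qquad \bar t\,\Psi_H^\tau=\varphi_H^\tau\,\bar t.$$
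Therefore $L_H=\Psi_H^1(L_0)$ is a Lagrangian bisection: $\bar s$ and $\bar t$ both map it diffeomorphically onto $M$, and the induced map of $M$ is $\varphi$.

**Proposition 6.** *The critical points of $\mathcal A_H$ correspond bijectively to the points $\xi_x\in L_0\cap L_H$. Each such $x$ is fixed by $\varphi$.*

*Proof.* For a path $\gamma$ in a source fibre, starting at the unit, put
$$I(\gamma)=\int_0^1\big(\theta^R(\dot\gamma)-H_\tau(t\gamma)\big)\,d\tau.$$
On closed paths, $I=-\mathcal A_H$. Let $g_x$ be the integral curve of $a_H^R$ from $1_x$. Put $b(x)=g_x(1)$ and $S(x)=I(g_x)$. Since $\lambda(X_{\widetilde H})-\widetilde H=\theta^R(a_H^R)-H\circ t$, Cartan's formula shows that $S$ is a generating function of $L_H$:
$$(\Psi_H^1\xi_x)(db\,v)=dS(v),\qquad v\in T_xM.\tag{2}$$

For variations tangent to the source fibre and vanishing at $\tau=0$,
$$\delta I=\theta^R(\delta\gamma(1))+\int_0^1\omega^R(\dot\gamma-a_H^R,\delta\gamma)\,d\tau.$$
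So a critical closed path equals $g_x$ for some $x$ with $b(x)=1_x$. In particular $\varphi(x)=x$.

Now vary such a path through closed paths with $\delta x=v$. Every $v$ occurs, because $s$ is a submersion. Subtract the variation field of the family $x\mapsto g_x$. The difference is tangent to the source fibre, vanishes at $0$, and equals $de\,v-db\,v$ at $1$. By (2),
$$\delta I=dS(v)+\xi_x(de\,v-db\,v)=(\Psi_H^1\xi_x-\xi_x)(db\,v).$$
The two covectors lie in $\Sigma$, so they agree on $\ker ds$, which is complementary to the image of $db$. Thus $g_x$ is critical exactly when $\Psi_H^1\xi_x=\xi_x$. ∎

## 3. Confinement of holomorphic curves

**Theorem 7.** *There is an $\Omega$-compatible almost complex structure $J$ on $\Sigma$ with the following property. For every compact $K\subset\Sigma$ and every $E>0$, some compact set contains all compact connected $J$-holomorphic curves of area at most $E$ with nonempty boundary in $K$.*

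The idea is to stretch $G$ transversally to the image of $\iota$. The uncontrolled geometry of $G$ and $\theta$ then enters every estimate divided by a large parameter $\Lambda$.

### 3.1 Frames and constants

Choose finitely many sections spanning $A$. Placing them in either summand of $B$ gives sections $\beta_i$ spanning $B$. Put $V_i=\iota\beta_i$ and $\theta_i=\theta(\beta_i)$. Choose finitely many vector fields spanning $TM$, and lift them through $s$ to fields $Y_j$ on $G$. The $V_i$ and $Y_j$ together span $TG$.

Call a constant *universal* if it is independent of $K$, $E$ and the parameters $N,\Lambda$ below. The form $\varpi$, its inverse and the structure functions of the $\beta_i$ come from the compact manifold $M$, so they have universal bounds. Projecting by $s$ also shows that
$$[V_i,Y_j]\ \text{ and }\ [Y_i,Y_j]\quad\text{have the form}\quad\sum_k c_kY_k+\sum_l e_lV_l.\tag{3}$$
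Here the $c_k$ are pulled back from $M$, hence universally bounded. The $e_l$ are merely smooth on $G$.

We study solutions of
$$\dot g=\sum_i u_iV_i+\varepsilon\sum_j u'_jY_j,\tag{4}$$
and call $\int|(u,u')|\,d\tau$ the *size* of a solution.

Fix a compact neighbourhood $\mathcal U$ of the units. Choose a universal $\delta_0\in(0,1]$ such that solutions of size at most $\delta_0$ which start at a unit and use only right-invariant fields exist and stay in $\mathcal U$. By invariance, a solution with $\varepsilon=0$ and size at most $\delta_0$, starting at $g$, stays in $\mathcal Ug\,\mathcal U^{-1}$.

Given $K$, put $W_0=q(K)$, and let $W_{k+1}$ be a compact neighbourhood of $\mathcal UW_k\mathcal U^{-1}$. Fix an integer $N$. Below, "for large $\Lambda$" means beyond a threshold depending on $K$ and $N$. For large $\Lambda$, Gronwall's inequality gives:

**(∗)** If $k\le N$ and $0\le\varepsilon(\tau)\le1/\Lambda$, then solutions of (4) of size at most $\delta_0$ starting in $W_k$ exist and stay in $W_{k+1}$.

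### 3.2 Two lemmas on flows

The combination of exponential coordinates with a lower bound on periods follows Stovall–Street [SS].

**Lemma 8.** *Let $R_1,\dots,R_p$ be vector fields with $[R_\alpha,R_\beta]=\sum c_{\alpha\beta}^\gamma R_\gamma$. Suppose that all solutions of $\dot x=\sum u_\alpha R_\alpha$, $x(0)=x_0$, of size at most $\delta_0$ exist, and that $|c^\gamma_{\alpha\beta}|\le C_0$ along them. Then every solution of size $\ell\le\delta'$ satisfies*
$$x(1)=\exp\Big(\sum v_\alpha R_\alpha\Big)x_0\quad\text{for some $v$ with}\quad\Big|v-\int_0^1u\Big|\le C'\ell^2.$$
*The constants $\delta',C'>0$ depend only on $p,\delta_0,C_0$.*

*Proof.* Put $\Phi(v)=\exp(\sum v_\alpha R_\alpha)x_0$ for $|v|<\delta_0$. The variational equation gives $d_v\Phi(\dot v)=\sum z_\gamma(1)R_\gamma(\Phi(v))$, where
$$z_\gamma'(\sigma)=\dot v_\gamma-\sum_{\alpha,\beta} v_\alpha z_\beta(\sigma)\,c^\gamma_{\alpha\beta}(\Phi(\sigma v)),\qquad z(0)=0.$$
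Thus $z(1)=D(v)\dot v$, with $D$ smooth and $D(v)=\mathrm{id}+O(|v|)$. Solve $\dot v=D(v)^{-1}u$ with $v(0)=0$. For small $\ell$ the solution exists, $|v|\le2\ell$, and $v(1)=\int u+O(\ell^2)$. By uniqueness, $\Phi(v(\tau))=x(\tau)$. ∎

We use an elementary form of Yorke's inequality [Y]: a vector field with Lipschitz constant $L<1$ on a subset of Euclidean space has no nonconstant 1-periodic orbit. Indeed, $\dot x$ has mean zero, so $\max|\dot x|\le L\max|\dot x|$.

**Lemma 9.** *There is a universal $\delta_1>0$ such that the following holds for large $\Lambda$. If $|(v,v')|\le\delta_1$ and $0\le\varepsilon\le1/\Lambda$, then every 1-periodic orbit of $\sum v_iV_i+\varepsilon\sum v'_jY_j$ in $W_{N+1}$ is constant.*

*Proof.* Write $V=\sum v_iV_i=a^R+b^L$. For small $\delta_1$, the sections $a$ and $b$ are so $C^1$-small that the following hold for $a$, and likewise for $b$:

* All 1-periodic orbits of $\rho(a)$ are constant.
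* At each zero $y$ of $\rho(a)$, the linearization of $\rho(a)$ and the endomorphism $c(y)\mapsto[c,a](y)$ of $A_y$ have spectral radius less than $1$.

First let $\varepsilon=0$, and consider a 1-periodic orbit through $g$. Its projections by $t$ and $s$ are constant, equal to $y$ and $x$, say. So $a_y$ and $b_x$ lie in the isotropy algebras. The orbit is
$$\exp(\tau a_y)\exp(-\tau b')\,g,\qquad b'=\mathrm{Ad}_g\,b_x,$$
and therefore $\exp a_y=\exp b'$.

We argue as in Lazard–Tits [LaT]. Both $\operatorname{ad}a_y$ and $\operatorname{ad}b'$ have spectral radius less than $1$. In particular $\exp$ is a local diffeomorphism at $a_y$. The curve $\sigma\mapsto\mathrm{Ad}_{\exp\sigma b'}a_y$ has constant exponential, so $[b',a_y]=0$. Then $z=a_y-b'$ satisfies $\exp z=1$, and $\operatorname{ad}z$ has spectral radius less than $2$. Since $e^{\operatorname{ad}z}=1$, we get $\operatorname{ad}z=0$. By (A3), $z=0$, so the orbit is constant.

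At a zero $g$ of $V$, the linearization preserves $\ker ds$. It acts there by $c\mapsto[c,a]$, and on the quotient by the linearization of $\rho(b)$. Its spectral radius is therefore less than $1$. In a suitable Euclidean norm on a small coordinate ball about $g$, all fields $C^1$-close to $V$ have Lipschitz constant less than $1$.

If the lemma failed, there would be nonconstant 1-periodic orbits in $W_{N+1}$ with $\varepsilon\to0$ and convergent coefficients. A subsequence would converge to a 1-periodic orbit of some $V$, hence to a zero of $V$. This contradicts Yorke's inequality in the ball just described. ∎

### 3.3 The metric

Write $P_j=P_{Y_j}$, $P=(P_j)_j$, and
$$w=(\Lambda^2+|P|^2)^{1/2}.$$
Define a Riemannian metric on $\Sigma$ by
$$\|\zeta\|^2=\min\Big\{|(u,u')|^2:\ dq(\zeta)=\sum u_iV_i+w^{-1}\sum u'_jY_j\Big\}+w^{-2}|dP(\zeta)|^2.$$
It is positive definite because $P_{V_i}=\theta_i\circ q$ on $\Sigma$ and the $V_i,Y_j$ span $TG$. For the same reason, the sets
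$$K_k=\{\xi\in\Sigma:\ q(\xi)\in W_k,\ w(\xi)\le2\Lambda e^k\}$$
are compact. For large $\Lambda$ we have $K\subset K_0$.

Since $|d\log w(\zeta)|\le\|\zeta\|$, property (∗) shows that a path of length at most $\delta_0$ from $K_k$ stays in $K_{k+1}$, for $k\le N$. Hence
$$\{\operatorname{dist}(\cdot,K)<N\delta_0\}\subset K_N.\tag{5}$$

**Lemma 10.** *There are universal $C,\delta>0$ such that the following hold for large $\Lambda$.*

*(a) Some compatible $J'$ on $\Sigma$ satisfies $\|\zeta\|^2\le C\,\Omega(\zeta,J'\zeta)$ on $K_N$.*

*(b) Every loop in $K_N$ of length $\ell\le\delta$ satisfies $|\oint\lambda|\le C\ell^2$.*

*Proof.* (a) A covector on $\Sigma$ of norm at most $1$ is the restriction of
$$\alpha=q^*\eta+w^{-1}\sum r_j\,dP_j,\qquad\text{where}\quad\sum\eta(V_i)^2+w^{-2}\sum\eta(Y_j)^2+|r|^2\le1.$$
By (1), the Poisson tensor of $\Sigma$ is given by Dirac's formula
$$\Omega_\Sigma^{-1}(\alpha,\alpha')=\Omega^{-1}(\alpha,\alpha')\pm\varpi^{-1}(\alpha\circ\Xi,\alpha'\circ\Xi).$$
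The first term is controlled by $w^{-1}\eta(Y_j)$ and $w^{-2}P_{[Y_i,Y_j]}$. The second is controlled by $\eta(V_i)$ and
$$w^{-1}dP_j(\Xi_{\beta_i})=w^{-1}\big(P_{[V_i,Y_j]}+Y_j\theta_i\big).$$
By (3) and $P_{V_l}=\theta_l$, each of these quantities is bounded on $K_N$ by a universal constant plus $C_W/\Lambda$, where $C_W$ depends only on $W_N$. For large $\Lambda$, the tensor $\Omega_\Sigma^{-1}$ thus has a universal bound $C$.

Write $\Omega=\langle T\cdot,\cdot\rangle$ on $\Sigma$, and put $J'=T|T|^{-1}$. Then $\Omega(\zeta,J'\zeta)=\langle|T|\zeta,\zeta\rangle\ge C^{-1}\|\zeta\|^2$.

(b) Let $\xi(\tau)$, $\tau\in[0,1]$, be the loop, with $\ell\le1$. Put $g=q\xi$, $g_0=g(0)$ and $\varepsilon=1/w(\xi(0))$. Along the loop, $e^{-1}\le\varepsilon w\le e$. So $g$ solves (4) with this constant $\varepsilon$ and with size at most $e\ell$. Also,
$$|\varepsilon P(\xi(0))|\le1,\qquad|\varepsilon P(\xi(\tau))-\varepsilon P(\xi(0))|\le e\ell.\tag{6}$$
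By the definition of $\Sigma$,
$$\oint\lambda=z_1+\sum_j\int_0^1u'_j\,\varepsilon P_j(\xi)\,d\tau,\qquad z_1:=\sum_i\int_0^1u_i\,\theta_i(g)\,d\tau.\tag{7}$$

The $\theta_i$ have no universal bound. To handle them, consider the following fields on $G\times\mathbb R$:
$$\widehat V_i=V_i+\theta_i\partial_z,\qquad\varepsilon Y_j,\qquad\partial_z.$$
If $[\beta_i,\beta_j]=\sum c_{ij}^k\beta_k$, then
$$[\widehat V_i,\widehat V_j]=\sum c_{ij}^k\widehat V_k-\varpi(\beta_i,\beta_j)\,\partial_z.$$
By (3), every non-universal coefficient in the remaining brackets carries a factor $\varepsilon$. So for large $\Lambda$ all structure functions are universally bounded on $W_{N+1}\times\mathbb R$.

The controls $(u,u',0)$ lead from $(g_0,0)$ to $(g_0,z_1)$. By (∗) and Lemma 8, for small $\ell$ so does the time-one flow of
$$\sum v_i\widehat V_i+\varepsilon\sum v'_jY_j+v_0\partial_z,$$
for some coefficients with
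$$(v,v')=\int(u,u')+O(\ell^2),\qquad v_0=O(\ell^2).$$
The implied constants are universal.

This trajectory projects to a 1-periodic orbit in $W_{N+1}$. For universally small $\ell$, the orbit is constant by Lemma 9. Hence
$$z_1=v_0+\sum v_i\theta_i(g_0),\qquad\sum v_iV_i(g_0)+\varepsilon\sum v'_jY_j(g_0)=0.$$
Pairing the second equation with $\xi(0)$ gives $z_1=v_0-\sum v'_j\,\varepsilon P_j(\xi(0))$. Substitute this in (7) and use (6):
$$\oint\lambda=v_0+\sum_j\Big(\int u'_j-v'_j\Big)\varepsilon P_j(\xi(0))+O(\ell^2)=O(\ell^2).\qquad∎$$

### 3.4 Proof of Theorem 7

First fix $K$ and $E$. Put $c=\min(\delta/\sqrt E,\,C^{-1/2})$. Choose, in this order, a number $R>4C\sqrt E/c$, an integer $N$ with $N\delta_0>R+2$, and a large $\Lambda$. Let $J$ be any compatible structure that agrees with $J'$ on $K_N\setminus K$. We show that every $J$-curve $u$ as in the theorem lies in $K_N$. The argument is a form of monotonicity [S].

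Smoothing the truncated distance function gives a smooth $h$ with
$$|h-\min(\operatorname{dist}(\cdot,K),R+2)|<\tfrac12,\qquad\|dh\|\le2.$$
By (5), $\{h\le R+1\}\subset K_N$. Also, $\{h\ge1\}$ is disjoint from $K$.

For $r\in[1,R+1]$, let $m(r)\le E$ be the area of the part of $u$ in $\{h\ge r\}$. For regular values $r$ of $h\circ u$, let $\ell(r)$ be the total length of its boundary circles.

If $\ell(r)\le\delta$, then Stokes' theorem and Lemma 10(b) give $m(r)\le C\ell(r)^2$. So in all cases $\ell(r)\ge c\sqrt{m(r)}$. Lemma 10(a) and the coarea formula give $-m'(r)\ge\ell(r)/(2C)$ almost everywhere.

If $m(R+1)>0$, then $(\sqrt m)'\le-c/(4C)$ almost everywhere on $[1,R+1]$. Since $m$ is monotone, this gives $Rc/(4C)\le\sqrt E$, contrary to the choice of $R$. Hence $u$ is locally constant on $\{h\circ u>R+1\}$. The domain is connected and its boundary maps to $K$, so this set is empty. Thus $u$ lies in $K_N$.

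To obtain a single $J$, we use disjoint shells, as in Groman [Gm]. Choose inductively a compact exhaustion $K^{(1)}\subset K^{(2)}\subset\cdots$ of $\Sigma$, such that the interior of $K^{(k+1)}$ contains the set $K_N$ constructed for $K=K^{(k)}$ and $E=k$. The resulting shells $K_N\setminus K$ have disjoint closures and form a locally finite family. Extend the structures prescribed on them to a compatible $J$ on $\Sigma$. ∎

## 4. Proofs of Theorem 3 and Corollary 4

**Parts (a) and (b).** We use the theorem of Floer [F] and Hofer [H]. Let $L$ be a closed Lagrangian such that all discs with boundary on $L$ have zero area, and let $\Psi$ be a Hamiltonian diffeomorphism. Then $\#(L\cap\Psi L)\ge\mathrm{cl}(L)+1$. If the intersection is transverse, then $\#(L\cap\Psi L)\ge\dim H_*(L;\mathbb F_2)$.

Compactness of the ambient manifold enters the proof only to keep the relevant strips in a compact set. We verify this bound for $L_0\subset\Sigma$.

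Cut off $H\circ\bar t$ away from the trace of $L_0$, obtaining a compactly supported $F$. Let $K$ be compact with $L_0\cup\operatorname{supp}F$ in its interior. The strips in question are the finite-energy, relatively compact solutions of
$$\partial_\sigma u+J_{\sigma,\tau}\big(\partial_\tau u-\chi(\sigma)X_{F_\tau}\big)=0,\qquad u(\mathbb R\times\{0,1\})\subset L_0.$$
Here $\chi:\mathbb R\to[0,1]$ equals $0$ or $1$ near each end and has total variation at most $2$. We take $J_{\sigma,\tau}=J$ outside $K$. The ends of every strip lie in the interior of $K$, so perturbations supported in $K$ suffice for transversality.

By exactness and Stokes' theorem, the energy is at most a constant $E$ depending only on $F$. Fix a compact neighbourhood $K^+$ of $K$, and a smooth function equal to $0$ on $K$ and to $1$ outside $K^+$. Cut $u$ along a regular intermediate level of this function. The outer pieces are compact $J$-curves of area at most $E$ with boundary in $K^+$. By Theorem 7, all strips lie in one compact set. Exactness excludes sphere and disc bubbles.

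The Floer–Hofer inequalities therefore hold for $L_0\cap L_H$. Since $L_0\cong M$, Proposition 6 gives (a) and (b).

**Part (c).** Openness is clear. Choose a finite-dimensional space $\mathcal V\subset C^\infty(M)$ whose differentials span every cotangent space. For $F\in\mathcal V$, the Hamiltonian $H^F_\tau=F+H_\tau\circ\varphi_F^{-\tau}$ has bisection $\Psi_F^1(L_H)$.

Both $\bar s$ and $\bar t$ are submersions along $L_H$. So the fields $X_{F\circ\bar t}$ span an $n$-dimensional space there, and this space is $\ker d\bar s$. Thus, for $F$ near $0$ and every $x$, the map $F\mapsto\Psi_F^1\Psi_H^1\xi_x$ is a submersion into $\bar s^{-1}(x)$. It follows that, near $F=0$,
$$\mathcal P=\{(x,F):\Psi_F^1\Psi_H^1\xi_x=\xi_x\}$$
is a manifold of dimension $\dim\mathcal V$, and $\mathcal P\to M$ is a submersion.

Regular values of $\mathcal P\to\mathcal V$ give transversal $H^F$. The preimage of $Z$ in $\mathcal P$ has measure zero, and so has its image in $\mathcal V$. Sard's theorem gives density. ∎

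**Regular Poisson structures.** Take $A$ to be the tangent bundle of the foliation and $G$ its monodromy groupoid. Condition (A3) is vacuous, and (A2) says that the leaves are symplectically aspherical. If the leaves are $\pi_1$-injective, then $G$ injects continuously into the fundamental groupoid of $M$, so it is Hausdorff. The claim about taut foliations follows from Novikov's theorem and Reeb stability.

**Proof of Corollary 4.** The $b^m$-tangent bundle is integrable because its anchor is generically injective [D]. Let $G$ be its source-simply connected groupoid. The orbits are the components of $Z$ and of $M\setminus Z$.

Each source fibre is a principal bundle over an orbit, with the isotropy group as structure group. The orbits have $\pi_2=0$. By the homotopy sequence, the source fibres have $\pi_2=0$, and the identity components of the isotropy groups are simply connected. This gives (A2) and (A3).

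For Hausdorffness it suffices to show that the units are closed. Let $g$ lie in their closure. Over $M\setminus Z$, the groupoid is a fundamental groupoid, so there $g$ is a unit.

Over $Z$, the element $g$ maps to a unit of the fundamental groupoid of $M$. By $\pi_1$-injectivity, $g=\exp(c\,z^m\partial_z)$ for some $c$, where $z$ locally defines $Z$. Suppose $c\neq0$. Then nearby arrows off $Z$ change $z$, and nearby arrows over $Z$ are not units by (A3). This contradicts the choice of $g$, so $c=0$.

Now apply Theorem 3(b) and (c). The orbits obtained are contractible in $M\setminus Z$, because they lift to loops in simply connected source fibres. ∎

## 5. Arbitrary Poisson structures

### 5.1 Approximate fixed points

We use the following results of Lu [Lu, Theorem 1.1 and Proposition 2.8]. Let $(X,\mu)$ be a complete Riemannian manifold with bounded curvature and positive injectivity radius. Let $(\Omega_k,J_k)$, $k\in[0,1]$, be a smooth family of symplectic forms and compatible structures, with uniform bounds
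$$\Omega_k(v,J_kv)\ge\alpha|v|_\mu^2,\qquad|\Omega_k|_\mu\le\beta,\qquad\alpha,\beta>0.$$
Then Gromov–Witten invariants with at least one compactly supported insertion are defined and independent of $k$. Moreover, the diameter of a stable map is bounded in terms of its area, $\alpha$, $\beta$ and $\mu$.

**Proposition 11.** *Let $(Q,\omega)$ be a connected symplectic manifold. Suppose that $J$ is compatible and that $\omega(\cdot,J\cdot)$ is complete, with bounded curvature and positive injectivity radius. If $H$, $\nabla H$ and $\nabla^2H$ are bounded, then $\inf_y d_Q(y,\varphi_H^1y)=0$.*

*Proof.* We use Gromov's graph construction [Gr]. Reparametrize time so that $H$ vanishes near $\tau=0,1$. Write $S^2=(\mathbb R\times\mathbb R/\mathbb Z)\cup\{\pm\infty\}$, with coordinates $(\sigma,\tau)$ and an area form $\nu$.

Fix $R>0$. Let $\chi(\sigma)$ be a compactly supported cutoff, equal to $1$ on $[-R,R]$, with total variation $2$. Let $\kappa:Q\to[0,1]$ be compactly supported with $|d\kappa|\le1$. Put $F=\chi\kappa H$. On $S^2\times Q$, set
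$$\Omega_k=c\nu+\omega+k\,dF\wedge d\tau.$$

The $\Omega_k$-orthogonal complement of $TQ$ is spanned by $\partial_\sigma$ and $\partial_\tau+kX_F$. For large $c$, the form $\Omega_k$ is uniformly positive on it. Let $J_k$ be $J$ on $TQ$, and the lift of the complex structure of $S^2$ on the complement. Lu's hypotheses hold for the product metric, with $c,\alpha,\beta$ independent of $k$ and $\kappa$.

For $k=0$, the curves in the class $[S^2\times\mathrm{pt}]$ are the spheres $S^2\times\{y\}$, and they are regular. So the genus-zero invariant with one point insertion and two fibre insertions equals $1$. Hence for $k=1$ there is a stable map in this class meeting a fixed compact set. Its diameter is bounded independently of $\kappa$. Taking $\kappa=1$ on a large enough ball, we may assume that $\kappa=1$ near its image.

Exactly one component has degree one over $S^2$. It is the graph of a map $u:S^2\to Q$ with
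$$\partial_\sigma u+J(\partial_\tau u-\chi X_H)=0.$$
The other components lie in fibres and have nonnegative $\omega$-area. So $\int u^*\omega\le0$, and
$$\iint|\partial_\sigma u|^2=\int u^*\omega-\iint\chi'(\sigma)H_\tau(u)\le2\sup|H|.$$

For some $\sigma_0\in[-R,R]$, the loop $\gamma=u(\sigma_0,\cdot)$ therefore satisfies
$$\int_0^1|\dot\gamma-X_H|^2\,d\tau\le\frac{\sup|H|}{R}.$$
The maps $\varphi_H^\tau$ are uniformly bi-Lipschitz. So the path $(\varphi_H^\tau)^{-1}\gamma(\tau)$ has length $O(R^{-1/2})$, and $d_Q(\gamma(0),\varphi_H^1\gamma(0))=O(R^{-1/2})$. Let $R\to\infty$. ∎

### 5.2 Proof of Theorem 1

By Zorn's lemma we may assume that $K$ is minimal. The points of $K$ where the Poisson structure has least rank form a closed union of leaves. So the rank is constant on $K$, say $2k$. If $k=0$, then $K$ is a fixed point. Assume $k>0$.

By Weinstein's splitting theorem, each point of $K$ has a chart in which $K=D\times T$. Here $D$ is a standard symplectic ball in $\mathbb R^{2k}$, and $T$ is closed in a transversal. The *plaques* $D\times\{\eta\}$ are open subsets of leaves.

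A metric on $M$ determines a compatible structure on each leaf, by polar decomposition. On the plaques, this structure and its metric are restrictions of data smooth in the whole chart. Finitely many smaller charts cover $K$. So every leaf $Q\subset K$, with the Hamiltonian $H|_Q$, satisfies the hypotheses of Proposition 11.

**(a)** Choose $y_i\in Q$ with $d_Q(y_i,\varphi y_i)\to0$. Any limit point in $K$ is fixed.

**(b)** Hamiltonian diffeomorphisms preserve $K$ and act transitively on each leaf. Suppose some $T$ has an isolated point. Then the corresponding leaf is embedded and open in $K$. By minimality it equals $K$, so $K$ is a compact leaf, which is excluded.

Thus each $T$ is perfect, hence uncountable. A leaf contains only countably many plaques of a chart, so $K$ has uncountably many leaves.

Suppose $\varphi$ has finitely many fixed points in $K$. Choose a leaf $Q\subset K$ containing none of them. We modify $\varphi|_Q$ so as to contradict Proposition 11.

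Take disjoint splitting charts centred at the fixed points. Near each fixed point $x=(0,0)$,
$$\varphi(z,\eta)=(\varphi_\eta(z),h(\eta)).$$
The $\varphi_\eta$ are symplectic embeddings of a closed ball $D_{4r}$, depending continuously on $\eta$ in $C^\infty$. For small $r$, the only fixed point of $\varphi_0$ is $0$. Put
$$T_x=\{\eta\text{ near }0:\ D\times\{\eta\}\subset Q,\ h(\eta)=\eta\}.$$
For $\eta\in T_x$, the map $\varphi_\eta$ has no fixed point.

If $0\notin\overline{T_x}$, make no change near $x$. Otherwise choose a small neighbourhood $T'$ of $0$ and fix $\eta_*\in T_x\cap T'$. For every $\eta\in T_x\cap T'$, the map $\varphi_\eta^{-1}\varphi_{\eta_*}$ is defined on $D_{3r}$ and is $C^3$-close to the inclusion. Its type II generating function is therefore that of the identity plus a $C^4$-small function.

Cut off this small function and scale it by $\tau\in[0,1]$. This gives an isotopy generated by a uniformly $C^2$-small Hamiltonian supported in $D_{2r}$. Its time-one map $\psi_\eta$ satisfies
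$$\varphi_\eta\psi_\eta=\varphi_{\eta_*}\quad\text{on }D_r.$$
On $\overline{D_{2r}\setminus D_r}$, the map $\varphi_\eta\psi_\eta$ is uniformly close to $\varphi_0$, which has no fixed point there. So if $T'$ is small enough, the displacement of $\varphi_\eta\psi_\eta$ on $D_{2r}$ has a positive lower bound independent of $\eta$.

The modified balls $D_{2r}\times\{\eta\}$ are uniformly separated in $Q$. So the $\psi_\eta$ together define a Hamiltonian diffeomorphism $\psi$ of $Q$, and Proposition 11 applies to $\varphi\psi$. Choose $y_i\in Q$ with $d_Q(y_i,\varphi\psi y_i)\to0$.

By the displacement bound, $y_i$ eventually lies outside all modified balls. Thus $d_Q(y_i,\varphi y_i)\to0$. A subsequence converges in $K$ to a fixed point $x$, so $y_i=(z_i,\eta_i)\to(0,0)$ in its chart. For large $i$, the points $y_i$ and $\varphi y_i$ lie in the same plaque, so $\eta_i\in T_x$. Then $0\in\overline{T_x}$, and $y_i$ eventually lies in a modified ball. This is a contradiction. ∎

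### 5.3 Proof of Corollary 2

The fixed points are isolated, hence finitely many. By Theorem 1(b), $M$ has a compact leaf $Q$. By [FO, LT], some fixed point $x\in Q$ has an orbit contractible in $Q$.

The conormal space of $Q$ at $x$ is the isotropy Lie algebra $\mathfrak g_x$, and $d_x\varphi$ acts on it by an inner automorphism (compare [GG]). To see this, split the anchor $T^*M|_Q\to TQ$. The splitting gives a bracket-preserving connection on the conormal bundle, with curvature in $\operatorname{ad}\mathfrak g$. Its holonomy along contractible loops is therefore inner. The derivation $[dH_\tau,\cdot]$, which generates the linearized flow, differs from this connection by inner derivations.

Suppose $\mathfrak g_x\ne0$. The analytic function $g\mapsto\det(g-1)$ on the connected group $\mathrm{Int}(\mathfrak g_x)$ vanishes at every $e^{\operatorname{ad}z}$, so it vanishes identically. This contradicts nondegeneracy at $x$. Hence $\mathfrak g_x=0$, so $Q$ is open and closed, and $Q=M$. The inequality now follows from [FO, LT]. ∎
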